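\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]

\let\Re=\undefined
\DeclareMathOperator{\Re}{Re}
\let\Im=\undefined
\DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ran}{Ran}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}

\begin{document}
\title[Evolution equations with square summable potentials]
{Evolution equations with square summable potentials: maximal estimates
and Sobolev norms for generic coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a maximal estimate for the evolution $X_t=i(k\Lambda+V(t))X$ with
Hermitian square summable $V$. For finite systems, it gives convergence up to
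diagonal phases for almost every $k$. The $2\times2$ case is the weak form of
the nonlinear Carleson conjecture for $SU(2)$. For the Schr\"odinger equation
on the circle with a real $L^2$ potential, it gives bounded $H^s$ norms for
$s<1/2$. For short-range potentials, we bound all Sobolev norms in the whole
range of decay $t^{-\gamma}$, $\gamma>1/2$.
\end{abstract}
\maketitle

We study the equation
\begin{equation}\label{main}
X_t=i(k\Lambda+V(t))X,
\end{equation}
where $\Lambda$ is real and diagonal, $V(t)$ is Hermitian, and $k$ is a real
coupling constant. The main example is the Schr\"odinger equation on the circle,
\begin{equation}\label{schr}
\psi_t=-ik\psi_{\theta\theta}+iV(t,\theta)\psi .
\end{equation}
Denisov \cite{D1} used analyticity in $k$ to show that, for square summable
$V$, the solution has asymptotics in the mean square sense with respect to $k$.
His estimates for individual $k$ require faster decay. For \eqref{schr} with
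$V=v(t)\cos\theta$, and for its analog on the nonnegative Fourier modes, he
proved that all Sobolev norms are bounded in time for a.e.\ $k$ if
$|v(t)|\lesssim t^{-\gamma}$ with $\gamma>3/4$
\cite[Theorems 5.1 and 5.4]{D1}. In \cite{D2}, the same decay of
$\|V(t,\cdot)\|_\infty$ was shown to control the $H^s$ norms, $s<1/2$, with no
smoothness in $\theta$.

Here we reach the critical decay. The following statements hold for a.e.\ $k$.
\begin{itemize}
\item If $V\in L^2(\R^+\times\mathbb T)$, the evolution \eqref{schr} is bounded
in $H^s$, $0<s<1/2$, uniformly in time, and the mass on each energy level has a
limit (Theorem \ref{sob}).
\item If $V$ is a trigonometric polynomial of bounded degree and
$V\log(2+t)\in L^2$, the evolution is bounded in every $H^s$ and has
asymptotics there (Theorem \ref{short}). This covers all $\gamma>1/2$.
\item For a finite system with simple frequencies and $V\in L^2$, the solution
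converges up to diagonal phases (Theorem \ref{finite} and
Corollary \ref{phases}).
\end{itemize}
Three examples show the limits of these results. No monotone majorant outside
$L^2$ keeps any positive Sobolev norm bounded. The integral estimate behind the
first statement fails for every $s>1/2$, which disproves the $H^1$ bounds
conjectured in \cite[Section 5]{D1} and \cite[Section 2]{D2}. The phases in the
third statement can diverge. We do not know whether the logarithm in the second
statement can be dropped when $s\ge1/2$.

The $2\times2$ system is the $SU(2)$ nonlinear Fourier transform, and its
convergence for $L^2$ potentials is known as the nonlinear Carleson problem.
Potentials in $L^p$, $p<2$, are covered by the method of Christ and Kiselev
\cite{CK}. Muscalu, Tao and Thiele \cite{MTT1} solved a Cantor group model at
$p=2$. There are results along lacunary sequences \cite{AMT} and for sparse
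potentials \cite{D5}. Poltoratski \cite{P1} approached the $SU(1,1)$ problem
through the dynamics of resonances. His sequel \cite{P2} describes the general
problem as open and proves a maximal estimate, on certain regular sets, for
potentials with bounded $L^1$ mass on dyadic intervals. Denisov \cite{D3,D4}
showed that the phase can diverge in the $SU(1,1)$ case, so that only the weak
form of the conjecture, which ignores the phase, can hold there. We treat
unitary systems only.

Our proof is organized like the proofs of Carleson's theorem \cite{C,F,LT}: we
sort points of the phase plane by size, count the trees of each size, and
estimate one tree at a time. The scheme was first used in a nonlinear setting
in \cite{MTT1}. The trace formula that we need comes from \cite{D1}, and the use
of reflection coefficients at complex points as local data is close in spirit to
\cite{BD}. The new step is the counting. We follow a random walk descending in
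the upper half-plane (a discrete form of the process in \cite{GV}) and cut out a
time interval whenever a new tree appears. The trace formula for the remaining
intervals gives a nonnegative supermartingale, and every cut lowers it by a
definite amount.

Section 1 contains the main estimate, in the case when the lowest frequency is
simple. Section 2 extends it to all finite systems, and Section 3 to the
Schr\"odinger equation. Section 4, which is independent of these and more
elementary, treats short-range potentials. The examples are in Section 5, and
two standard lemmas are in the Appendix.

We write $A\lesssim B$ for $A\le CB$. The constants $C,c>0$ are absolute unless
stated otherwise; in particular, they do not depend on the dimension. For
$J=[t_1,t_2]$ and $z=x+iy$, let $X_J(z)$ be the propagator of \eqref{main} from
$t_1$ to $t_2$ with $k=z$, and let $X(t,k)=X_{[0,t]}(k)$. Scalar products are
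linear in the first argument, and $P^\perp=1-P$ for a projection $P$. The
Poisson kernel is $p_y(x)=\pi^{-1}y/(x^2+y^2)$. The sine of the angle between
two complex lines is
$\sin(\xi,\zeta)=\|\xi\wedge\zeta\|/(\|\xi\|\,\|\zeta\|)$.

\section{The model case of a simple lowest frequency}

In this section the space is finite-dimensional and contains a unit vector $e$
such that
\[
\Lambda e=0,\qquad \Lambda\ge1\ \text{ on } e^\perp,\qquad
\langle V(t)e,e\rangle=0 .
\]
We assume that $V$ is integrable and compactly supported on $\R$, and that
\[
I(V)=\int_\R\|\Lambda^{-1/2}V(t)e\|^2dt<\infty .
\]
No estimate will depend on the support of $V$ or on its block in $e^\perp$.

For a closed interval $J$ and $t\in J$, put $J^-=J\cap(-\infty,t]$,
$J^+=J\cap[t,\infty)$, and
\begin{gather*}
f_J(t,z)=X_{J^-}(z)e,\qquad g_J(t,z)=X_{J^+}(z)^*e,\\
a_J(z)=\langle X_J(z)e,e\rangle=\langle f_J,g_J\rangle,\qquad
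m_J(z)=-\log|a_J(z)|^2 .
\end{gather*}
These make sense for unbounded $J$ too, because $e$ does not move where $V=0$.
The equation gives
\begin{equation}\label{diss}
\partial_t\|f_J\|^2=-2y\langle\Lambda f_J,f_J\rangle,\qquad
\partial_t\|g_J\|^2=2y\langle\Lambda g_J,g_J\rangle .
\end{equation}
Thus $\|f_J\|,\|g_J\|\le1$ and $m_J\ge0$ for $y\ge0$. Where $a_{J^\pm}\ne0$,
define $u_J,w_J\in e^\perp$ by
\[
f_J=a_{J^-}(e+u_J),\qquad g_J=\overline{a_{J^+}}\,(e+w_J).
\]
Then $u_J$ is analytic in $z$, $w_J$ is antianalytic, and
\begin{gather}
m_{J^-}=\log\frac{1+\|u_J\|^2}{\|f_J\|^2},\qquad
m_{J^+}=\log\frac{1+\|w_J\|^2}{\|g_J\|^2},\label{half}\\
m_J=m_{J^-}+m_{J^+}-2\log|1+\langle u_J,w_J\rangle| .\label{junction}
\end{gather}
We omit the index of $f,g,u,w$ when $J=\R$. The first lemma is essentially the
trace formula of \cite{D1}.

\begin{lemma}\label{trace}
For every $J$, we have
\begin{itemize}
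\item[(a)] $|a_J(z)-1|\le I(V)/y$ for $y>0$;
\item[(b)] $\int p_{y-y'}(x-x')\,m_J(x'+iy')\,dx'\le m_J(x+iy)$ for $0<y'<y$;
\item[(c)] $\int m_J(x+iy)\,dx\le2\pi I(V)$ for $y\ge0$;
\item[(d)] $\tanh(m_J(z')/4)\le e^r\tanh(m_J(z)/4)$ if the hyperbolic distance
between $z,z'\in\mathbb C^+$ is at most $r$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $f_J=a(t)e+b(t)$ with $b\perp e$. Then $a'=i\langle b,Ve\rangle$ and
$(\|b\|^2)'=-2y\|\Lambda^{1/2}b\|^2-(|a|^2)'$. Since $|a|\le1$ and $b$ vanishes
initially,
\[
y\int_J\|\Lambda^{1/2}b\|^2dt\le\int_J|a'|\,dt
\le\Bigl(I(V)\int_J\|\Lambda^{1/2}b\|^2dt\Bigr)^{1/2}.
\]
Hence $\int_J|a'|\le I(V)/y$, which gives (a). The function $a_J$ is analytic
and bounded by $1$ in $\mathbb C^+$, so (b) is the mean value inequality and (d)
is the Schwarz--Pick lemma. To get (c), multiply (b) by $\pi y$, let
$y\to\infty$, and use (a) and Fatou's lemma. Another application of Fatou's
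lemma covers the real line.
\end{proof}

The letter $\omega$ will denote a half-open dyadic interval on the $k$-axis, and
$\hat\omega$ its parent. Let $z_\omega$ be the point at height $|\omega|$ above
the center of $\omega$, and let $Q_\omega(r)$ be the closed hyperbolic disc of
radius $r$ about $z_\omega$. Then $z_{\hat\omega}\in Q_\omega(1)$, and
\begin{equation}\label{box}
x+iy\in Q_\omega(6)\quad\text{if}\quad
\dist(x,\omega)\le4|\omega|,\quad |\omega|/8\le y\le2|\omega| .
\end{equation}

Let $\eta_0$ be a small absolute constant, $0<\eta\le\eta_0$, and $L\ge2$. We
call a family $\D$ of dyadic intervals \emph{admissible} if it contains the
parents of its members and has two properties.
\begin{itemize}
\item[(A)] $m_J(z_{\hat\omega})\le\eta$ for all $\omega\in\D$ and all $J$.
\item[(B)] If $\omega'\subset\omega$ belong to $\D$ and
$L|\omega||t-t'|\le1$, then
\[
\bigl|\sin\bigl(f(t,z_\omega),f(t,z_{\omega'})\bigr)
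-\sin\bigl(f(t',z_\omega),f(t',z_{\omega'})\bigr)\bigr|
\le\sqrt\eta\,\bigl(L|\omega||t-t'|\bigr)^{1/32}.
\]
\end{itemize}
An interval $\omega\in\D$ is \emph{bad} if $\sup_Jm_J(z_\omega)>\eta$. By (A),
the bad intervals are disjoint.

\begin{proposition}\label{key}
In an admissible family, the total length of the bad intervals is at most
$C(\log L)^3I(V)/\eta$.
\end{proposition}

We fix $\D$ until the end of the proof. By (A), Lemma \ref{trace}(d), and
\eqref{half},
\begin{equation}\label{apriori}
m_J(z)\lesssim\eta,\qquad \|u_J(t,z)\|+\|w_J(t,z)\|\lesssim\sqrt\eta
\qquad(\omega\in\D,\ z\in Q_\omega(8))
\end{equation}
for all $J$ and $t\in J$. Choose $\eta_0$ so that both quantities are at most
$1/2$. Then $\|f_J\|,\|g_J\|\ge1/2$ at these points. Note also that
$\sin(e+\xi,e+\zeta)$ is comparable to $\|\xi-\zeta\|$ when $\xi,\zeta\perp e$
have norms at most $1/2$.

For $\omega\in\D$, the function $A(t,z)=u(t,z)-w(t,z)$ is harmonic in $z$ on
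$Q_\omega(8)$. Define the \emph{size}
\[
\sigma(t,\omega)=\max_{z\in Q_\omega(7)}\|A(t,z)\| .
\]
Since $\partial_zu=\partial_zA$ and $\partial_{\bar z}w=-\partial_{\bar z}A$,
the gradient estimate for harmonic functions gives
\begin{equation}\label{step}
\|u(t,z)-u(t,z_\omega)\|+\|w(t,z)-w(t,z_\omega)\|\lesssim\sigma(t,\omega),
\qquad z\in Q_\omega(6).
\end{equation}

Our first step is to show that where $A$ is large, one can lower $m_J$ by
cutting out a short time interval.

\begin{lemma}\label{cut}
There is $C_1\ge2$ with the following property. Let $0<\delta\le\sqrt\eta$ and
$R\ge C_1\log(2\sqrt\eta/\delta)$. Suppose that $\omega\in\D$,
$z\in Q_\omega(7)$, $\|A(t,z)\|\ge\delta$, and $J\supset[t-R/y,t+R/y]$. Then
there is $r\in[0,R/y]$ such that the intervals $J_1=J\cap(-\infty,t-r]$ and
$J_2=J\cap[t+r,\infty)$ satisfy
\[
m_{J_1}(z)+m_{J_2}(z)\le m_J(z)-c\delta^2 .
\]
\end{lemma}

\begin{proof}
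The extension of $\Lambda$ to the second exterior power by the Leibniz rule is
at least $1$. Hence $\|\wedge^2X_{J'}(z)\|\le e^{-y|J'|}$ for every interval
$J'$. If $J$ has a finite left end $t_1$, this gives
\[
\|f(t)\wedge f_J(t)\|\le e^{-R}\|f(t_1)\wedge e\|\lesssim e^{-R}\sqrt\eta .
\]
If the left end is infinite, $f_J=f$. The same argument applies to $g$, so
$\|u-u_J\|+\|w-w_J\|\lesssim e^{-R}\sqrt\eta$ at time $t$. For large $C_1$, we
conclude that $\sin(f_J(t),g_J(t))\gtrsim\delta$.

Put
\begin{align*}
E(r)&=m_J+\log\|f_J(t-r)\|^2+\log\|g_J(t+r)\|^2,\\
h(r)&=\|u_J(t-r)\|^2+\|w_J(t+r)\|^2 .
\end{align*}
Then $E\le m_J\lesssim\eta$, and
$E(0)=-\log\bigl(1-\sin^2(f_J(t),g_J(t))\bigr)\gtrsim\delta^2$. By \eqref{diss}
and $\Lambda\ge1$ on $e^\perp$, we have $E'\ge yh$. By \eqref{half},
\[
m_J-m_{J_1}-m_{J_2}\ge E(r)-h(r).
\]
If $h>E/2$ on all of $[0,R/y]$, then $E(R/y)\ge e^{R/2}E(0)$, which contradicts
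$E\lesssim\eta$ for large $C_1$. So for some $r$ we have
$E(r)-h(r)\ge E(r)/2\ge E(0)/2$.
\end{proof}

The next lemma counts separated pairs of large size. Put $C_2=8e^7C_1$.

\begin{lemma}\label{count}
{\rm(a)} Let $0<\delta\le\sqrt\eta$ and $R=C_2\log(2\sqrt\eta/\delta)$. Let
$\mathcal F$ be a family of pairs $(t,\omega)$ with $\omega\in\D$ and
$\sigma(t,\omega)>\delta$. Assume that $|t-t'|>R/|\omega'|$ for any two distinct
pairs $(t,\omega)$, $(t',\omega')$ in $\mathcal F$ with
$\omega'\subset\omega$. Then
\[
\sum_{(t,\omega)\in\mathcal F}|\omega|\lesssim\sqrt\eta\,\delta^{-3}I(V).
\]

{\rm(b)} Disjoint dyadic intervals with $m_\R(z_\omega)>\eta/2$ have total
length at most $CI(V)/\eta$.
\end{lemma}

\begin{proof}
(a) We may assume that $\mathcal F$ is finite. By \eqref{apriori},
$\|\nabla_zA\|\lesssim\sqrt\eta/|\omega|$ on $Q_\omega(7)$. So for each pair
there is a horizontal segment $S\subset Q_\omega(7)$ on which
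$\|A(t,\cdot)\|\ge\delta/2$, with $|S|\gtrsim\delta|\omega|/\sqrt\eta$. Let
$y_0>\dots>y_{M-1}$ be the heights of these segments, and let $y_M=y_{M-1}/2$.

Consider the random walk $z_j=x_j+iy_j$. The point $x_0$ is distributed
according to Lebesgue measure. The increments $x_{j+1}-x_j$ are independent of
$x_0$ and of each other, and have densities $p_{y_j-y_{j+1}}$. The underlying
measure is infinite, but for fixed $x_0$ it is a probability measure. We denote
the full integral by $\mathbb E$. By translation invariance, we may also regard
$x_M$ as distributed according to Lebesgue measure, and then $x_j-x_M$ has
density $p_{y_j-y_M}$.

Say that $(t,\omega)$ is \emph{visited} if $x_M\in\omega$ and $z_j\in S$, where
$y_j$ is the height of $S$. Since $y_j-y_M$ is comparable to $|\omega|$, this
event has measure
\begin{equation}\label{visit}
\int_\omega\int_{\Re S}p_{y_j-y_M}(x-k)\,dx\,dk\gtrsim|S| .
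\end{equation}

Along the walk we maintain a finite set of marked times and a finite family
$\mathcal J$ of intervals. Initially there are no marks and
$\mathcal J=\{\R\}$. Put $R'=C_1\log(4\sqrt\eta/\delta)$. At step $j$, go in a
fixed order through the pairs $(t,\omega)$ whose segments contain $z_j$. If $t$
is within $2R'/y_j$ of a mark, do nothing. Otherwise, mark $t$. Every interval
removed earlier is centered at a mark and has radius at most $R'/y_j$, because
the heights decrease. Thus $[t-R'/y_j,t+R'/y_j]$ lies in one interval
$J\in\mathcal J$. Replace $J$ by the intervals $J_1,J_2$ given by
Lemma \ref{cut} for $\delta/2$. Taking the smallest possible $r$ makes the
procedure measurable.

The nonnegative sum $\sum_{J\in\mathcal J}m_J(z_j)$ drops by at least
$c\delta^2$ with each new mark. The family $\mathcal J$ depends only on the past
of the walk. So, by Lemma \ref{trace}(b), the conditional expectation of this
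sum does not increase when $z_j$ is replaced by $z_{j+1}$. Therefore
\[
c\delta^2\,\mathbb E\,\#\{\text{marks}\}\le\int m_\R(x+iy_0)\,dx\le2\pi I(V).
\]

Every visited pair $(t,\omega)$ has a mark within
$2R'/y_j\le2e^7R'/|\omega|\le R/(2|\omega|)$ of $t$. The intervals of two
visited pairs are nested, since both contain $x_M$. By the separation
assumption, the two pairs cannot share a mark. Hence there are at least as many
marks as visited pairs, and \eqref{visit} gives
$\delta\eta^{-1/2}\sum|\omega|\lesssim\delta^{-2}I(V)$.

(b) Take finitely many such intervals and use the same walk with the segments
$S=\omega+i|\omega|$. By Lemma \ref{trace}(d), $m_\R\ge c\eta$ on each $S$. The
events in \eqref{visit} are now disjoint, and $\max_jm_\R(z_j)\ge c\eta$ on each
of them. The maximal inequality for the nonnegative supermartingale $m_\R(z_j)$
bounds the measure of their union by $2\pi I(V)/(c\eta)$.
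\end{proof}

Now we fix the time and estimate the oscillation of $u$ where the size is small.
For $\omega_0\in\D$, define the \emph{tree}
\[
\mathcal T(t,\omega_0,\delta)=\{\omega\in\D:\ \omega\subset\omega_0,\
\sigma(t,\omega')\le\delta\text{ whenever }
\omega\subset\omega'\subset\omega_0\}.
\]

\begin{lemma}\label{tree}
There is $C_3$ such that, for every integer $n\ge1$, the union of the intervals
$\omega\in\mathcal T(t,\omega_0,\delta)$ with
$\|u(t,z_\omega)-u(t,z_{\omega_0})\|>C_3n\delta$ has measure at most
$2^{-n}|\omega_0|$.
\end{lemma}

\begin{proof}
We may assume that the tree $\mathcal T$ is nonempty and, after discarding very
short intervals, finite. Put $U(z)=u(t,z)-u(t,z_{\omega_0})$ and
$W(z)=w(t,z)-w(t,z_{\omega_0})$. Then $\|U-W\|\le2\delta$ on $Q_\omega(7)$ for
$\omega\in\mathcal T$. Let $K$ be a large constant, and let $\mathcal B$ consist
of the maximal $\omega\in\mathcal T$ with $\|U(z_\omega)\|>K\delta$. Let
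$\mathcal T'$ consist of the members of $\mathcal T$ that are not strictly
contained in a member of $\mathcal B$. Define
\[
\gamma(x)=\min_{\omega\in\mathcal T'}
\Bigl(|\omega|+\tfrac12\dist(x,\omega)\Bigr),\qquad
G=\{x:\gamma(x)<|\omega_0|\}.
\]
Then $|\gamma'|\le1/2$, and $G$ lies within distance $2|\omega_0|$ of
$\omega_0$.

Suppose that $\gamma(x)\le y\le|\omega_0|$. The minimizing interval is contained
in some $\omega\in\mathcal T'$ with $|\omega|\le y<2|\omega|$, and
$\dist(x,\omega)\le2y$. By \eqref{box}, $x+iy\in Q_\omega(6)$. Thus
$\langle U,W\rangle$ is analytic on the region between the graph of $\gamma$ and
the line $y=|\omega_0|$, and $\|U-W\|\le2\delta$ there. Cauchy's theorem and
\eqref{step} give
\[
\int_G\langle U,W\rangle(x+i\gamma(x))\,(1+i\gamma'(x))\,dx
=\int_G\langle U,W\rangle(x+i|\omega_0|)\,dx=O(\delta^2|\omega_0|).
\]
Take real parts. With all functions evaluated on the graph,
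\[
2\Re\int_G\langle U,W\rangle\,dx
\le\frac12\int_G(\|U\|^2+\|W\|^2)\,dx+C\delta^2|\omega_0| .
\]
Expanding $\|U-W\|^2\le4\delta^2$, we obtain
$\int_G\|U(x+i\gamma(x))\|^2dx\lesssim\delta^2|\omega_0|$.

If $x$ is in the middle half of $\omega\in\mathcal B$, then
$|\omega|/8\le\gamma(x)\le|\omega|<|\omega_0|$. So $x\in G$, and
$\|U(x+i\gamma(x))\|\ge(K-C)\delta$ by \eqref{box} and \eqref{step}. For a
sufficiently large absolute $K$, it follows that
$\sum_{\mathcal B}|\omega|\le|\omega_0|/2$. By maximality and \eqref{step}, we
also have $\|U(z_\omega)\|\le(K+C)\delta$ for $\omega\in\mathcal B$. Repeating
the argument inside each member of $\mathcal B$ proves the lemma with
$C_3=K+C$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Let $\kappa\in(0,1/2)$ be a small constant, to be fixed at the end. The other
constants will not depend on it. For $n\ge0$, put
\[
\delta_n=\frac{2^{-n}\kappa\sqrt\eta}{\log L},\qquad
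R_n=C_2\log\frac{2\sqrt\eta}{\delta_n}.
\]
By Lemma \ref{trace}(a) and \eqref{half}, $u(t,z)$ and $w(t,z)$ tend to zero as
$y\to\infty$, uniformly in $t$ and $x$. So $\sigma(t,\omega)\le\delta_n$ for all
sufficiently long $\omega$, and we can construct a family $\mathcal F_n$ by
going through $\D$ from longer intervals to shorter ones. For each $\omega$,
choose a maximal set of times $t$ with $\sigma(t,\omega)>\delta_n$ that are more
than $R_n/|\omega|$ away from each other and from all times chosen for the
ancestors of $\omega$. Add these pairs $(t,\omega)$ to $\mathcal F_n$.
Lemma \ref{count}(a) applies to this family.

Let $\mathcal E$ be the union of the following sets:
\begin{itemize}
\item the intervals $\omega$ with $(t,\omega)\in\mathcal F_0$ for some $t$;
\item for each $n\ge1$ and $(t,\omega)\in\mathcal F_n$, the set given by
Lemma \ref{tree} for $\mathcal T(t,\omega,\delta_{n-1})$, with $4n$ in place
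of $n$;
\item the bad intervals with $m_\R(z_\omega)>\eta/2$.
\end{itemize}
Lemmas \ref{count} and \ref{tree} give
\[
|\mathcal E|\lesssim\sum_{n\ge0}2^{-4n}\sqrt\eta\,\delta_n^{-3}I(V)
+\frac{I(V)}\eta\lesssim\kappa^{-3}(\log L)^3\frac{I(V)}\eta .
\]
It remains to show that every bad interval is contained in $\mathcal E$.
Suppose that $\omega_*$ is bad and $k\in\omega_*\setminus\mathcal E$.

Fix any $t\in\R$. For $\omega\supset\omega_*$, let $n(\omega)$ be the least $n$
for which there is $(t',\omega')\in\mathcal F_n$ with $\omega'\supset\omega$ and
$|t-t'|\le2R_n/|\omega|$. Put $n(\omega)=\infty$ if there is no such $n$. The
function $n(\omega)$ is nondecreasing in $|\omega|$ and tends to infinity with
$|\omega|$. Also $n(\omega)\ge1$, since $k\notin\mathcal E$. The maximality in
the construction of $\mathcal F_n$ shows that
\begin{equation}\label{free}
\sigma(\tau,\omega'')\le\delta_n\quad\text{if}\quad n(\omega)>n,\quad
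\omega''\supset\omega,\quad|\tau-t|\le R_n/|\omega| .
\end{equation}
Indeed, otherwise some pair $(t',\omega')\in\mathcal F_n$ with
$\omega'\supset\omega''$ would satisfy $|t'-\tau|\le R_n/|\omega''|$, and then
$|t-t'|\le2R_n/|\omega|$.

Write
\[
u(t,z_{\omega_*})=\sum_{\omega\supset\omega_*}
\bigl(u(t,z_\omega)-u(t,z_{\hat\omega})\bigr).
\]
By \eqref{step} and \eqref{free}, the terms with $n(\omega)=\infty$ vanish, and
each term with $n(\omega)=n$ has norm at most $C\delta_n$. The intervals with
$n(\omega)=n$, if there are any, form a finite run of consecutive intervals
$\omega^1\supset\dots\supset\omega^p$. Let $(t',\omega')\in\mathcal F_n$ be a
pair from the definition of $n(\omega^1)$. Let $\nu$ be the least positive
integer with
\[
2^{2-\nu}R_nL\le(\delta_n/\sqrt\eta)^{32}.
\]
Then $\nu\lesssim n+\log L+\log(1/\kappa)$, and the first $\nu$ terms of the run
contribute at most $C\nu\delta_n$.

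If $p>\nu$, the other terms add up to
$u(t,z_{\omega^p})-u(t,z_{\omega^\nu})$. We have
$L|\omega^\nu||t-t'|\le(\delta_n/\sqrt\eta)^{32}$, so (B) gives
\[
\|u(t,z_{\omega^p})-u(t,z_{\omega^\nu})\|
\lesssim\|u(t',z_{\omega^p})-u(t',z_{\omega^\nu})\|+\delta_n .
\]
Moreover, $|t-t'|\le1/|\omega^p|\le R_{n-1}/|\omega^p|$ and
$n(\omega^p)>n-1$. By \eqref{free}, both $\omega^p$ and $\omega^\nu$ belong to
$\mathcal T(t',\omega',\delta_{n-1})$. They contain the point
$k\notin\mathcal E$, so the right-hand side is at most $Cn\delta_n$. Summing
over the runs, we get
\begin{equation}\label{improved}
\sup_t\|u(t,z_{\omega_*})\|
\lesssim\sum_{n\ge1}\bigl(n+\log L+\log(1/\kappa)\bigr)\delta_n
\lesssim\kappa\log(1/\kappa)\sqrt\eta .
\end{equation}

Finally, let $J=[t_1,t_2]$; it is enough to consider bounded intervals. Apply
\eqref{junction} to $\R$ at the point $t_2$, and then to $(-\infty,t_2]$ at the
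point $t_1$. Using $m\ge0$, \eqref{apriori}, and \eqref{improved}, we obtain at
$z=z_{\omega_*}$
\[
m_J\le m_\R+C\sqrt\eta\,\bigl(\|u(t_1)\|+\|u(t_2)\|\bigr)
\le\eta/2+C\kappa\log(1/\kappa)\,\eta .
\]
For small $\kappa$ this is at most $\eta$, so $\omega_*$ is not bad. This
contradiction finishes the proof.
\end{proof}

\begin{theorem}\label{model}
For $0<\eta\le\eta_0$,
\[
\bigl|\{k\in\R:\ \sup_Jm_J(k)>\eta\}\bigr|
\lesssim\log^3(2+\|\Lambda\|)\,\frac{I(V)}\eta .
\]
\end{theorem}

\begin{proof}
Let $\D$ consist of the dyadic intervals all of whose strict ancestors $\omega$
satisfy $\sup_Jm_J(z_\omega)\le\eta$. It has property (A), and it contains all
long intervals by Lemma \ref{trace}(a).

To check (B), take $k\in\omega'$ and let $z$ be $z_\omega$ or $z_{\omega'}$. The
unit vector $\xi=f(t,z)/\|f(t,z)\|$ solves
\[
\xi'=i(k\Lambda+V)\xi+i(z-k)\Lambda\xi+y\langle\Lambda\xi,\xi\rangle\xi .
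\]
By \eqref{apriori}, which uses only (A), the last two terms have norm at most
$C|\omega|\|\Lambda\|\sqrt\eta$. So between $t'$ and $t$ both unit vectors are
moved by the same unitary operator, up to an error
$C\|\Lambda\|\sqrt\eta\,|\omega||t-t'|$. This gives (B) with $L=C\|\Lambda\|$.

If $k$ lies in no bad interval, then $m_J(z_\omega)\le\eta$ for all $J$ and all
$\omega\ni k$. By continuity, $m_J(k)\le\eta$. Now apply
Proposition \ref{key}.
\end{proof}

\section{The case of an $N\times N$ system}

Let $\Lambda$ have diagonal entries $\lambda_1\le\dots\le\lambda_N$, and let
$V\in L^1_{\rm loc}(\R^+)$ be Hermitian. Fix $j$ with
$\lambda_j<\lambda_{j+1}$. Denote the projection onto the first $j$ coordinates
by $P_j$, and put
\[
I_j(V)=\sum_{l\le j<n}\frac1{\lambda_n-\lambda_l}\int_0^\infty|V_{ln}(t)|^2dt .
\]
This is the quantity that appears in \cite[Theorem 3.1]{D1}.

The exterior power $\wedge^jX$ solves \eqref{main} with $\Lambda$ and $V$ acting
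by the Leibniz rule. Subtract $\tr(\Lambda P_j)$ and $\tr(VP_j)$ from these two
operators, which multiplies the solution by a scalar. With
$e=e_1\wedge\dots\wedge e_j$, we get a system of the kind considered in
Section 1, except that the lower bound on $e^\perp$ is
$\lambda_{j+1}-\lambda_j$. The new diagonal operator has norm at most
$j(\lambda_N-\lambda_1)$. The new potential maps $e$ to a combination of the
basis vectors in which one $e_l$, $l\le j$, is replaced by some $e_n$, $n>j$,
with coefficients $\pm V_{nl}$. Hence the integral $I$ for this system equals
$I_j(V)$, and
\begin{equation}\label{det}
m_J(z)=-\log|\det P_jX_J(z)P_j|^2-2y|J|\tr(\Lambda P_j),
\end{equation}
where the determinant is taken on $\Ran P_j$. For real $k$, let $s_{\min}$ be
the least singular value of $P_jX_J(k)P_j$. Unitarity gives
\begin{equation}\label{off}
\|[P_j,X_J(k)]\|^2=\|P_j^\perp X_J(k)P_j\|^2=1-s_{\min}^2\le m_J(k).
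\end{equation}

\begin{theorem}\label{finite}
If $I_j(V)<\infty$, then for every $\varepsilon>0$
\[
\bigl|\{k:\ \sup_{J\subset\R^+}\|P_j^\perp X_J(k)P_j\|>\varepsilon\}\bigr|
\lesssim\log^3\Bigl(2+j\,\frac{\lambda_N-\lambda_1}{\lambda_{j+1}-\lambda_j}\Bigr)
\frac{I_j(V)}{\varepsilon^2},
\]
where the supremum is over bounded intervals. Moreover, for a.e.\ $k$, the
projection $X(t,k)^*P_jX(t,k)$ has a limit as $t\to\infty$.
\end{theorem}

\begin{proof}
By monotone convergence, we can assume that $V$ has compact support. The
estimate is invariant under rescaling of $k$, so we can take
$\lambda_{j+1}-\lambda_j=1$. The set is empty for $\varepsilon\ge1$, so it is
enough to treat $\varepsilon^2\le\eta_0$. The estimate now follows from
Theorem \ref{model} and \eqref{off}.

Apply it to $V\chi_{[T,\infty)}$. We see that
$\sup_{J\subset[T,\infty)}\|[P_j,X_J(k)]\|$ tends to zero in measure as
$T\to\infty$. It is monotone in $T$, so it tends to zero a.e. The norm of the
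increment of $X^*P_jX$ over $J$ equals $\|[P_j,X_J]\|$, and the Cauchy criterion
applies.
\end{proof}

\begin{corollary}\label{phases}
Assume that $\lambda_1<\dots<\lambda_N$ and $V_{ln}\in L^2(\R^+)$ for $l\ne n$.
Then for a.e.\ $k$ there are diagonal unitary matrices $D(t,k)$ such that
$D(t,k)X(t,k)$ has a limit as $t\to\infty$.
\end{corollary}

\begin{proof}
The rank one projections $X^*(P_l-P_{l-1})X$ converge. So each row of $X$
converges up to a unimodular factor.
\end{proof}

{\bf Remark 1.} For the system
\begin{equation}\label{su2}
X_t=i\begin{bmatrix}0&q(t)\\ \bar q(t)&k\end{bmatrix}X,\qquad q\in L^2(\R^+),
\end{equation}
with entries $x_{ln}$, Theorem \ref{finite} gives
\[
\bigl|\{k:\ \sup_{t>0}|x_{21}(t,k)|>\varepsilon\}\bigr|
\lesssim\varepsilon^{-2}\|q\|_2^2 .
\]
By Corollary \ref{phases}, $|x_{11}|$ converges a.e. The limit is positive a.e.\
by Lemma \ref{trace}(c) and Fatou's lemma, so $x_{12}/x_{11}$ converges as well.
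Letting the amplitude of $q$ tend to zero, one recovers Carleson's weak type
inequality, which was not used in the proof.

\section{Applications to the Schr\"odinger evolution on the circle}

Let $\mathcal Z$ be either $\mathbb Z$ or $\{0,1,2,\dots\}$. On
$\ell^2(\mathcal Z)$, take
\[
\Lambda e_n=n^2e_n,\qquad V_{nl}(t)=q_{n-l}(t),
\]
where $q_n(t)$ are the Fourier coefficients of a real function $V(t,\theta)$.
The first choice gives \eqref{schr}. The second gives the model of
\cite[Theorem 5.1]{D1}. As in \cite{D1}, we assume that
$\|V(t,\cdot)\|_\infty\in L^1_{\rm loc}(\R^+)$, so that the Duhamel series
defines a unitary propagator. This norm does not enter the estimates. We put
\[
\|V\|_2^2=\sum_n\int_0^\infty|q_n(t)|^2dt,\qquad
\|\psi\|_{H^s}^2=\sum_n(1+|n|)^{2s}|\psi_n|^2,
\]
and let $\Pi_N$ be the projection onto the modes $|n|<N$.

Theorem \ref{finite} cannot be applied directly, since $\Lambda$ is unbounded.
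Instead we run Proposition \ref{key} at many gaps at once. The bounds at the
higher gaps will supply property (B) at the lower ones.

\begin{theorem}\label{gap}
For every integer $N\ge1$ and $0<\varepsilon<1$,
\[
\bigl|\{k:\ \sup_{J\subset\R^+}\|\Pi_N^\perp X_J(k)\Pi_N\|>\varepsilon\}\bigr|
\lesssim\frac{\log^4(2N/\varepsilon)}{N\varepsilon^2}\,\|V\|_2^2 .
\]
\end{theorem}

\begin{proof}
We can assume that $\varepsilon^2\le\eta_0$ and that $V$ has compact support in
time. The propagators for the potentials $\Pi_{N_*}V\Pi_{N_*}$ converge strongly
to $X_J(k)$ as $N_*\to\infty$ \cite[Lemma 4.1]{D1}. By Fatou's lemma, it is
enough to prove the estimate on $\Ran\Pi_{N_*}$ with a constant independent of
$N_*$.

Call the numbers $N,2N,4N,\dots$ \emph{levels}. For a level $M<N_*$, use the
exterior power from Section 2 with the projection $\Pi_M$. Its gap is
$2M-1\ge1$, so Section 1 applies to it. Denote the corresponding quantities by
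$m_J^M$ and $I^M$. For $M\ge N_*$, put $m^M_J=0$; formula \eqref{det} remains
true.

If $|l|<M\le|n|$, then $|n-l|+|n+l|\ge2M$, and so
\[
\frac1{n^2-l^2}\le\frac1{2M}\Bigl(\frac1{|n-l|}+\frac1{|n+l|}\Bigr).
\]
For fixed $n-l$, there are at most $\min(|n-l|,2M)$ such pairs, and the numbers
$n+l$ are distinct nonzero integers. Therefore
\begin{equation}\label{IM}
I^M\lesssim M^{-1}\log(2M)\,\|V\|_2^2 .
\end{equation}

Put $\eta_M=\varepsilon^2(N/M)^{1/2}$. Let $\D$ consist of the dyadic intervals
all of whose strict ancestors $\omega$ satisfy
$\sup_Jm_J^M(z_\omega)\le\eta_M$ at every level $M$. Property (A) holds at each
level, and \eqref{apriori} gives
\begin{equation}\label{levels}
m^M_J(z_\omega)\lesssim(N/M)^{1/2}\qquad(\omega\in\D).
\end{equation}
We claim that (B) holds at level $M$ with $L=(CM^3/\varepsilon)^{32}$. Granting
this, Proposition \ref{key} and \eqref{IM} bound the total length of the
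intervals that are bad at some level by
\[
C\sum_M\frac{\log^4(2M/\varepsilon)}{M\eta_M}\,\|V\|_2^2
\lesssim\frac{\log^4(2N/\varepsilon)}{N\varepsilon^2}\,\|V\|_2^2 .
\]
Outside these intervals $\sup_Jm^N_J(k)\le\varepsilon^2$, and \eqref{off}
finishes the proof.

We turn to the claim. Let $\omega\in\D$, $J=[t',t]$, and
$h=|\omega||J|\le1$. Let $M'=M'(h)$ be the least level that is at least
$Nh^{-1/4}$. Put $Y=X_J(z_\omega)$. Since $1-s^2\le-\log s^2$ for each singular
value $s$ of $\Pi_{M'}Y\Pi_{M'}$, we get from \eqref{det} and \eqref{levels}
\begin{equation}\label{iso}
\|\Pi_{M'}(1-Y^*Y)\Pi_{M'}\|
\le m_J^{M'}(z_\omega)+2h\tr(\Lambda\Pi_{M'})\lesssim N^3h^{1/8}.
\end{equation}
Let $\omega'\subset\omega$ belong to $\D$. Estimate \eqref{iso} also holds for
each dyadic interval between $\omega'$ and $\omega$, with its own smaller $h$
and a level which is at least $M'$. Apply Lemma \ref{schwarz} to consecutive
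intervals and sum the geometric series. This gives
\begin{equation}\label{const}
\|(X_J(z_{\omega'})-Y)\Pi_{M'}\|\lesssim N^{3/2}h^{1/16}.
\end{equation}

Now fix the level $M$ and assume that $Lh\le1$, so that $M'\ge M$. Let
$\mathcal W_M(z)$ be the image of $\Ran\Pi_M$ under the evolution from before
the support of $V$ up to time $t'$. The product of the squared cosines of the
principal angles between $\mathcal W_{M'}(z)$ and $\Ran\Pi_{M'}$ is at least
$\exp(-m^{M'}_{(-\infty,t']}(z))$, by \eqref{half}. Since
$\mathcal W_M\subset\mathcal W_{M'}$, estimate \eqref{levels} shows that
\begin{equation}\label{tail}
\|\Pi_{M'}^\perp\xi\|\lesssim h^{1/16}\|\xi\|
\qquad\text{for }\xi\in\mathcal W_M(z_\omega)\cup\mathcal W_M(z_{\omega'}).
\end{equation}
Choose orthonormal bases $\xi_1,\dots,\xi_d$ of $\mathcal W_M(z_\omega)$ and
$\xi'_1,\dots,\xi'_d$ of $\mathcal W_M(z_{\omega'})$, where $d\le2M$. The
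vectors $f(t',z_\omega)$ and $f(t',z_{\omega'})$ are proportional to the wedge
products of these bases. Hence
\[
1-\sin^2\bigl(f(t',z_\omega),f(t',z_{\omega'})\bigr)
=\frac{|\det\langle\xi_i,\xi_j'\rangle|^2}
{\det\langle\xi_i,\xi_j\rangle\,\det\langle\xi'_i,\xi'_j\rangle}.
\]
The same formula holds at time $t$ with the vectors $Y\xi_i$ and
$X_J(z_{\omega'})\xi'_i$. By \eqref{iso}, \eqref{const}, and \eqref{tail}, this
replacement changes each scalar product by at most $\beta=CN^3h^{1/16}$. All six
matrices are contractions, so each determinant changes by at most $d^2\beta$.
This number is less than $1/4$ when $Lh\le1$. Thus the sine changes by at most
\[
Cd\sqrt\beta\le CM^{5/2}h^{1/32}\le\sqrt{\eta_M}\,(Lh)^{1/32},
\]
which is (B).
\end{proof}

\begin{theorem}\label{sob}
Let $V\in L^2(\R^+\times\mathbb T)$ and $0<s<1/2$. For every set $E\subset\R$ of
finite measure,
\begin{equation}\label{maxsob}
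\int_E\sup_{t>0}\|X(t,k)\|_{H^s\to H^s}^2\,dk\le C_s\bigl(|E|+\|V\|_2^2\bigr).
\end{equation}
In particular, the supremum is finite for a.e.\ $k$. Moreover, for a.e.\ $k$,
all projections $X(t,k)^*\Pi_NX(t,k)$ converge in norm as $t\to\infty$.
Consequently, $\sum_{|l|=n}|\psi_l(t,k)|^2$ has a limit for every $n$ and every
initial value in $\ell^2$.
\end{theorem}

\begin{proof}
Let $Y_N(k)=\sup_J\|\Pi_N^\perp X_J(k)\Pi_N\|\le1$. Integrating the estimate of
Theorem \ref{gap} over $N^{-1/2}<\varepsilon<1$, we get
\[
\int_EY_N^2\,dk\lesssim N^{-1}\bigl(|E|+\log^5(2N)\|V\|_2^2\bigr).
\]
We have $\|\Pi_N^\perp X\psi\|\le\|\Pi_N^\perp\psi\|+Y_N\|\psi\|$. The quantity
$\|\psi\|_{H^s}^2$ is comparable to
$\|\psi\|^2+\sum_NN^{2s}\|\Pi_N^\perp\psi\|^2$, where $N$ runs over the powers
of $2$. Thus $\|X\|^2_{H^s\to H^s}\le C_s(1+\sum_NN^{2s}Y_N^2)$, and
\eqref{maxsob} follows. The convergence is proved as in Theorem \ref{finite}.
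\end{proof}

\section{The short-range interactions}

We keep the setting of Section 3 and assume that $q_0=0$ and $q_n=0$ for
$|n|>b$. Put $v^2=\sum_n|q_n|^2$. Let $V^0$ be the part of the matrix $V$ formed
by the entries with $|n|=|l|$, and let $\Psi$ solve $\Psi'=iV^0\Psi$,
$\Psi(0)=1$. This unitary operator commutes with $\Lambda$, does not depend on
$k$, and fixes $e_n$ for $|n|>b/2$. For a potential proportional to
$\cos\theta$, we have $\Psi=1$.

By a \emph{weight} we mean a positive sequence $\mu_n$, $n\ge0$, such that
$\mu_{n+1}/\mu_n$ is bounded above and away from zero. Let $\|\cdot\|_\mu$ be
the operator norm in the space with the norm
$(\sum_n\mu_{|n|}^2|\psi_n|^2)^{1/2}$.

The proof below combines the Rademacher--Menshov argument with a dyadic form of
Young integration \cite{L}. Related variation norm methods were applied to the
nonlinear Fourier transform in \cite{OSTTW} and to \eqref{schr} in \cite{D2}.

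\begin{theorem}\label{short}
Assume that
\[
\int_0^\infty v^2(t)\log^2(2+t)\,dt<\infty .
\]
Then for a.e.\ $k$ and every weight $\mu$, the operator
$Z(t)=\Psi(t)^{-1}e^{-ikt\Lambda}X(t,k)$ converges in the norm $\|\cdot\|_\mu$
as $t\to\infty$. In particular, for a.e.\ $k$,
\[
\sup_{t>0}\|X(t,k)\|_{H^s\to H^s}<\infty\qquad\text{for all }s,
\]
and the solution with initial value $e_0$ is an entire function of $\theta$,
bounded in every horizontal strip uniformly in $t$.
\end{theorem}

\begin{proof}
Here the constants may depend on $b$ and on the set
$E=\{k:k_1\le|k|\le k_2\}$, where $0<k_1<k_2$ are fixed. We have
$Z'=i\widetilde VZ$ with
\[
\widetilde V=e^{-ikt\Lambda}Be^{ikt\Lambda},\qquad B=\Psi^{-1}(V-V^0)\Psi .
\]
The entries $B_{nl}$ vanish unless $0<\bigl||n|-|l|\bigr|\le b$. They are
bounded by $Cv(t)$, and all but finitely many of the nonzero ones equal
$q_{n-l}$. Any matrix $T$ with this band structure satisfies
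$\|T\|_\mu\le C_\mu\|T\|$.

Put $\Gamma_J(k)=\int_J\widetilde V\,dt$. As in the proof of
\cite[Theorem 5.1]{D1}, for $F\in L^2(\R)$ we have
\[
\sum_{j\ne0}\int_E|F(jk)|^2dk
=\int_\R|F(\xi)|^2\sum_{j:\,\xi/j\in E}|j|^{-1}\,d\xi\lesssim\|F\|_2^2 .
\]
For fixed $n-l$, the numbers $n^2-l^2$ are distinct. Bounding the operator norm
by the Hilbert--Schmidt norm and using Plancherel's theorem, we get
\begin{equation}\label{gamma}
\int_E\|\Gamma_J(k)\|^2dk\lesssim\int_Jv^2dt .
\end{equation}
Also, $\|\Gamma_J\|^2\lesssim|J|\int_Jv^2$ for every $k$.

Consider the block $\Delta_i=[2^{2^i},2^{2^{i+1}}]$. Let $\mathcal P_\ell$ be
its partition into $2^\ell$ equal intervals, and put
\[
\gamma_{i,\ell}^2=\sum_{J\in\mathcal P_\ell}\|\Gamma_J\|^2,\qquad
S_i=\sum_{\ell\ge0}\gamma_{i,\ell},\qquad
G_i=\sum_{\ell\ge1}\ell\,\gamma_{i,\ell}^2 .
\]
The two bounds on $\Gamma_J$ give
$\int_E\gamma_{i,\ell}^2\,dk\lesssim\min(1,2^{-\ell}|\Delta_i|)\int_{\Delta_i}v^2$.
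Hence
\[
\int_E(S_i^2+G_i)\,dk\lesssim4^i\int_{\Delta_i}v^2dt .
\]
The right-hand side is summable in $i$ by assumption. In particular,
$\|\gamma_{i,0}\|_{L^2(E)}=O(2^{-i})$. So for a.e.\ $k\in E$,
\begin{equation}\label{good}
S_i\to0,\qquad\sum_i(\gamma_{i,0}+G_i)<\infty .
\end{equation}
Fix such a $k$ and a weight $\mu$. From now on all norms, including those in the
definition of $\gamma_{i,\ell}$, are taken in $\|\cdot\|_\mu$. Relations
\eqref{good} remain true.

Let $Z_J$ be the propagator for $Z$. Fix $i$ so large that $G_i\le1/3$, and put
\[
D_J=\|Z_J-1-i\Gamma_J\|_\mu,\qquad d_\ell=\sum_{J\in\mathcal P_\ell}D_J,\qquad
\Sigma_\ell=\sum_{\ell'\ge\ell}d_{\ell'} .
\]
For short $J$, the Duhamel series gives $D_J\le C_\mu|J|\int_Jv^2$. Thus
$d_\ell=O(2^{-\ell})$ and $\Sigma_\ell\to0$. If $J_1,J_2$ are the halves of $J$,
then
\[
D_J\le D_{J_1}+D_{J_2}+\|Z_{J_1}-1\|_\mu\|Z_{J_2}-1\|_\mu .
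\]
Summing, we get $d_\ell\le(1+d_{\ell+1})d_{\ell+1}+\gamma_{i,\ell+1}^2$, and
iteration yields
\[
d_\ell\le e^{\Sigma_{\ell+1}}\sum_{\ell'>\ell}\gamma_{i,\ell'}^2,\qquad
\Sigma_\ell\le e^{\Sigma_{\ell+1}}G_i .
\]
Since $2G_i\le\log2$, downward induction from large $\ell$ gives
$\Sigma_0\le2G_i$.

It follows that $\|Z_{\Delta_i}-1\|_\mu\le\gamma_{i,0}+2G_i$, which is summable
in $i$. An initial segment $J$ of $\Delta_i$ is a union of nonoverlapping
intervals, at most one from each $\mathcal P_\ell$. So
$\|Z_J-1\|_\mu\le\exp(S_i+2G_i)-1$, which tends to zero. This proves that $Z(t)$
converges. The factors $\Psi$ and $e^{ikt\Lambda}$ preserve the weighted norms,
and the last assertions follow with $\mu_n=(1+n)^s$ and $\mu_n=e^{\alpha n}$.
\end{proof}

The assumption holds if $v(t)\lesssim t^{-1/2}(\log t)^{-\beta}$ for large $t$
with $\beta>3/2$, provided that $v$ is locally square summable. Without the
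logarithm, Theorem \ref{sob} gives only $s<1/2$.

\medskip
{\bf Open problem.} For a short-range potential in $L^2$, are the $H^s$ norms
with $s\ge1/2$ bounded in time for a.e.\ $k$?

\section{Sharpness of the results}

The first example shows that square summability is the exact threshold for
monotone majorants. In particular, $\gamma=1/2$ is not allowed. Random forcing
is a familiar source of growth; see, e.g., \cite{EKS}.

\begin{proposition}\label{random}
Let $\alpha(t)$ be a positive nonincreasing function on $[0,\infty)$ that tends
to zero and is not in $L^2$. There is a real $v$ with $|v|\le\alpha$ such that,
for $V=v(t)\cos\theta$ and $\psi(0)=e_0$, and for a.e.\ $k$,
\[
\sup_{t>0}\|\psi(t,k)\|_{H^s}=\infty\qquad\text{for all }s>0 .
\]
\end{proposition}

\begin{proof}
Put $\alpha_j=\alpha(j+1)$. On $[j,j+1)$, let
$v=\xi_j\alpha_j\chi_{[j,j+\tau_j]}$. Here $\xi_j=\pm1$ and $\tau_j\in[0,1]$ are
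independent and uniformly distributed. Fix $k$, and let $B$ be the matrix of
$\cos\theta$. The propagator over $[j,j+1]$ is
\[
U_j=e^{ik\Lambda}\bigl(1+i\xi_j\alpha_jB_{\tau_j}+O(\alpha_j^2)\bigr),\qquad
B_\tau=\int_0^\tau e^{-ikt\Lambda}Be^{ikt\Lambda}dt .
\]
Let $\rho_j$ be the expectation of the projection onto $\psi(j)$, so that
$\rho_{j+1}=\mathbb E\,U_j\rho_jU_j^*$. Using Hilbert--Schmidt norms and
comparing the two values of $\xi_j$, we get
\[
\|\rho_j\|^2-\|\rho_{j+1}\|^2=\mathbb E\|U_j\rho_jU_j^*-\rho_{j+1}\|^2
\ge\alpha_j^2\Bigl(\int_0^1\|[B_\tau,\rho_j]\|^2d\tau-C\alpha_j\Bigr).
\]
Since $\sum\alpha_j^2=\infty$, the integral tends to zero along a subsequence.
We may assume that $\rho_j$ converges weakly in the Hilbert--Schmidt class to
some $\rho$ along it. Then $[B_\tau,\rho]=0$ for a.e.\ $\tau$. As
$B_\tau/\tau\to B$ strongly when $\tau\to0$, we get $[B,\rho]=0$. The operator
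$\rho$ is compact and self-adjoint, and $B$ has no eigenvalues, so $\rho=0$.

Thus $\mathbb E\|\Pi_N\psi(j)\|^2\to0$ along the subsequence. Almost surely,
$\inf_j\|\Pi_N\psi(j)\|=0$ for every $N$, and all positive Sobolev norms are
unbounded. Fubini's theorem completes the proof.
\end{proof}

The second example is an accelerated lattice, which drags the solution to high
frequencies for all $k\in[1,2]$ at once. This mechanism is used in experiments
with cold atoms \cite{Peik}. The proof is a standard adiabatic expansion
\cite{N}.

\begin{proposition}\label{lattice}
Fix an integer $m\ge2$ and $s>0$. For small $F>0$, put $T=F^{-m}$ and
$V=-2\cos(\theta+Ft^2)\chi_{[0,T]}(t)$. The solution of \eqref{schr} with
$\psi(0)=1$ satisfies
\[
\|\psi(T,k)\|_{H^s}\ge c(m,s)\,T^{s(1-1/m)},\qquad k\in[1,2].
\]
Since $\|V\|_2^2=2T$, estimate \eqref{maxsob} fails for every $s>1/2$, even at a
fixed time and for the initial value $1$.
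\end{proposition}

\begin{proof}
Here the constants depend on $m$. Put $\beta=Ft/k$. Up to a scalar unimodular
factor, the sequence $\zeta_n=e^{-inFt^2}\psi_n$ solves $\zeta'=iH(\beta)\zeta$,
where
\[
(H(\beta)\zeta)_n=k(n-\beta)^2\zeta_n-\zeta_{n-1}-\zeta_{n+1}.
\]
This operator has compact resolvent. By the Perron--Frobenius theorem, its
lowest eigenvalue $E_0$ is simple and has a positive unit eigenvector
$\varphi_0$. Both are smooth in $(\beta,k)$. For $j\ge1$, define
$\varphi_j\perp\varphi_0$ by
\[
(H-E_0)\varphi_j=-\frac ik\,\partial_\beta\varphi_{j-1}
+\sum_{l=1}^jE_l\varphi_{j-l},
\]
where $E_j$ is chosen to make the right-hand side orthogonal to $\varphi_0$.
Replacing $\beta$ by $\beta+1$ conjugates $H$ by the shift. So all these
functions and their derivatives are bounded uniformly in $\beta\in\R$ and
$k\in[1,2]$. The function
\[
\tilde\zeta(t)=\exp\Bigl(i\int_0^t\sum_{j=0}^mF^jE_j\,dt'\Bigr)
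\sum_{j=0}^mF^j\varphi_j
\]
therefore satisfies
$\|\tilde\zeta'-iH\tilde\zeta\|\le CF^{m+1}\|\tilde\zeta\|$. By Duhamel's
formula and Gronwall's lemma, on $[0,T]$ it differs by $O(F^{m+1}T)=O(F)$ from
the exact solution with the same initial value. The exact evolution is unitary,
so
\[
|\langle\zeta(T),\varphi_0(\beta(T))\rangle|
=\langle e_0,\varphi_0(0)\rangle+O(F)\ge c .
\]
Finally, $\sum_n(n-\beta)^2|\varphi_{0,n}|^2\le E_0+2\le C$. Hence a fixed
portion of the mass of $\psi(T)$ lies within a bounded distance of the frequency
$\beta(T)\ge T^{1-1/m}/2$.
\end{proof}

We leave open whether \eqref{maxsob} holds at $s=1/2$. The last example shows
that the factor $D$ in Corollary \ref{phases} is needed, so the limit asked for
in the open problem of \cite[Section 1]{D1} need not exist. We adapt to
\eqref{su2} the logarithmic growth of the phase found in \cite{MTT2} and used
for $SU(1,1)$ in \cite{D3,D4}.

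\begin{proposition}\label{phase}
There is $q\in L^2(\R^+)$ such that, for a.e.\ $k$, the entry $x_{11}(t,k)$ of
the solution to \eqref{su2} has no limit as $t\to\infty$.
\end{proposition}

\begin{proof}
Take $\phi$ as in Lemma \ref{bump}, a large integer $M$, a real $k_0$, and
$\varepsilon^2=\pi/\log M$. Form a block by concatenating the potentials
\[
\varepsilon M^{-1}\phi(t/M)\,e^{-i(k_0+j/M)t},\quad0\le t\le M,
\qquad j=1,\dots,M .
\]
The block has $L^2$ norm $\varepsilon$. Up to a phase in the second component,
the $j$-th propagator is that of Lemma \ref{bump} with $\xi_j=M(k-k_0)-j$.

Let $k\in[k_0+1/2,k_0+1]$, and stop after the last piece with $\xi_j\ge1$. Each
factor so far is within $O(\varepsilon\xi_j^{-2})$ of a diagonal unitary matrix
with first entry $e^{-i\varepsilon^2/\xi_j}$. Since
$\sum\xi_j^{-1}=\log M+O(1)$, the product is within $O(\varepsilon)$ of a
diagonal matrix with first entry $-1$. So $x_{11}$ changes sign over this time
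interval, up to an error $O(\varepsilon)$.

Concatenate such blocks with $\sum\varepsilon^2<\infty$, choosing the numbers
$k_0$ so that the intervals $[k_0+1/2,k_0+1]$ cover every point infinitely
often. If $x_{11}(t,k)$ converges, its limit must be zero. By Remark 1, this can
happen only on a set of measure zero.
\end{proof}

\section{Appendix}

The first lemma is a form of the Schwarz lemma for the propagator.

\begin{lemma}\label{schwarz}
For a finite system with $\Lambda\ge0$ and for $z,z'\in\mathbb C^+$,
\[
\|(X_J(z')-X_J(z))\xi\|\le\frac{|z-z'|}{2\sqrt{yy'}}
\bigl(\|\xi\|^2-\|X_J(z)\xi\|^2\bigr)^{1/2}.
\]
\end{lemma}

\begin{proof}
Split $J$ into $J^\pm$ at the point $t$. Duhamel's formula gives
\[
\langle(X_J(z')-X_J(z))\xi,\zeta\rangle
=i(z'-z)\int_J\langle\Lambda X_{J^-}(z)\xi,X_{J^+}(z')^*\zeta\rangle\,dt .
\]
As in \eqref{diss}, we have
\begin{gather*}
2y\int_J\|\Lambda^{1/2}X_{J^-}(z)\xi\|^2dt=\|\xi\|^2-\|X_J(z)\xi\|^2,\\
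2y'\int_J\|\Lambda^{1/2}X_{J^+}(z')^*\zeta\|^2dt\le\|\zeta\|^2 .
\end{gather*}
Now apply the Cauchy--Schwarz inequality.
\end{proof}

\begin{lemma}\label{bump}
Fix a real $\phi\in C_0^\infty(0,1)$ with $\|\phi\|_2=1$. For
$q=\varepsilon\phi$, $0<\varepsilon\le1$, and $k=\xi\ge1$, the solution to
\eqref{su2} satisfies, at $t=1$,
\[
x_{11}=e^{-i\varepsilon^2/\xi}+O(\varepsilon^2\xi^{-2}),\qquad
|x_{12}|=|x_{21}|=O(\varepsilon\xi^{-2}).
\]
\end{lemma}

\begin{proof}
We have $x_{11}'=iqx_{21}$ and
\[
x_{21}(t)=i\int_0^te^{i\xi(t-\tau)}qx_{11}\,d\tau
=-\frac{qx_{11}}\xi+\frac1\xi\int_0^te^{i\xi(t-\tau)}(qx_{11})'\,d\tau .
\]
Hence $x_{21}=O(\varepsilon/\xi)$ and $x_{11}'=O(\varepsilon^2/\xi)$. A second
integration by parts in the term containing $q'$ gives
$x_{21}=-qx_{11}/\xi+O(\varepsilon\xi^{-2})$. Substitute this into the equation
for $x_{11}$ and use $q(1)=0$.
\end{proof}

\end{document}
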